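\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\sigma}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GHC}{\mathrm{GHC}}
\newcommand{\Ex}{{\textstyle\bigwedge}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[The generalized Hodge conjecture for powers of K3 surfaces]{Half of the generalized Hodge conjecture for powers of K3 surfaces of Picard number at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective K3 surface with a genus one fibration, for instance any K3 surface of Picard number at least five. We show that the Hodge conjecture for $X^2$ implies the generalized Hodge conjecture for all powers of $X$, in every degree $k$ and every coniveau $c\leq k/4$. The hypothesis holds unless $X$ has real multiplication by a field other than $\Q$. We deduce the full generalized Hodge conjecture for the squares of these surfaces, and for varieties of $\mathrm{K3}^{[n]}$-type of dimension at most ten with Picard number at least six and endomorphism field $\Q$.
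\end{abstract}
\maketitle

\section*{Introduction}

\subsection{The determinant and the coniveau filtration}
Let $X$ be a complex projective K3 surface, let $T(X)$ be its rational transcendental lattice, and let $E$ be the field of Hodge endomorphisms of $T(X)$. The Hodge conjecture for $X^2$ asks for the elements of $E$ to be algebraic. This is trivial if $E=\Q$, and it was proved by Buskin \cite{Bus} and Huybrechts \cite{Huy19} if $E$ is a CM field. In the CM case the Hodge conjecture for all powers follows \cite{RM}. For totally real $E$, Varesco \cite{Var} showed that exceptional Hodge classes appear on higher powers, the simplest being the determinant $\det T(X)$.

Grothendieck's generalized Hodge conjecture \cite{Gro} predicts more: a sub-Hodge structure of $H^k(X^n,\Q)$ whose types $(p,q)$ all satisfy $p,q\geq c$ should be supported in codimension $c$. Here $0\leq c\leq k/2$, and the end point $c=k/2$ is the Hodge conjecture. A new problem arises already on $X^2$. The Hodge structure $\Ex^2T(X)$ has no classes of type $(4,0)$, so it should be supported on a divisor. This is the cohomological counterpart of a conjecture of Voisin \cite{Voi} on zero-cycles. She proved her conjecture for Kummer surfaces and for a ten-dimensional family of double planes, and Laterveer \cite{Lat} treated further families.

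Outside the CM case, the results on all powers that we know of go through abelian varieties and need a large Picard number. Varesco \cite{Var} proves the Hodge conjecture for the powers of the members of two four-dimensional families. Floccari \cite{Flo} does so for countably many such families, all of generic Picard number $16$; see also \cite{FF}. A proof of the Hodge conjecture for all products of K3 surfaces was announced in October 2026 \cite{OAI}, but it was withdrawn because of a sign error; see \cite{LS}.

\subsection{The main theorem}
We call $X$ \emph{elliptic} if it has a genus one fibration, with or without a section. This is equivalent to $\mathrm{NS}(X)$ being isotropic, so it holds whenever the Picard number is at least five \cite[Ch.~11, Sec.~1]{Huy16}. Elliptic K3 surfaces form countably many $18$-dimensional families. For them we prove the lower half of the generalized Hodge conjecture on all powers.

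\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $X$ be an elliptic K3 surface. Assume that $E$ is $\Q$ or a CM field or, more generally, that the Hodge conjecture holds for $X^2$. Then the generalized Hodge conjecture holds for $H^k(X^n,\Q)$ in coniveau $c$, for all $n$, all $k$, and all $c\leq k/4$. For $X^2$ it holds in every degree and every coniveau.
\end{thm}

In particular, the conjecture holds in coniveau one on all powers of $X$, and every Hodge class of codimension $p$ is supported in codimension $\lfloor p/2\rfloor$. For some hyper-K\"ahler varieties the method gives the whole conjecture.

\begin{thm}[Theorem \ref{HK}]\label{intro HK}
Let $Y$ be a projective hyper-K\"ahler variety of $\mathrm{K3}^{[n]}$-type with Picard number at least six, whose transcendental lattice has endomorphism field $E$. Assume that $E$ is $\Q$ or a CM field. Then the generalized Hodge conjecture holds for $H^k(Y,\Q)$ in coniveau $c\leq k/4$. It holds in every degree and every coniveau if $n=2$, or if $n\leq5$ and $E=\Q$.
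\end{thm}

We fall short of the Hodge conjecture for all powers: we do not prove that $\det T(X)$ is algebraic. What we obtain for this class is the following.

\begin{prop}[Corollary \ref{det}]\label{intro det}
Let $X$ be any elliptic K3 surface and let $r\coloneqq\dim T(X)$. Then $\det T(X)$ is supported in codimension $\lfloor r/2\rfloor$, and the subspace $\det T(X)\otimes T(X)^{\otimes(r-2)}$ of $H^*(X^{2r-2},\Q)$ is supported in codimension $r-1$.
\end{prop}

If the factor $T(X)^{\otimes(r-2)}$ could be cancelled from the last statement, the determinant would be algebraic; see Remark \ref{cancel}.

\subsection{Outline of the proof}
The Kuga--Satake variety plays no role. The geometric step is to show that $\Ex^2T(X)$ is supported on a divisor. The fourfold $X^2$ is fibred over $\p^1\times\p^1$ in products of two elliptic curves. We replace each fibre by the K3 surface which Inose \cite{Ino} attached to it; see \cite{KK} for a modern account. The equation of this surface is symmetric in the two curves, so the new fibration descends to $\Sym^2\p^1=\p^2$. Its total space is a hypersurface of degree $24$ in $\p(1,1,1,4,6,12)$ and is therefore uniruled. As in the work of Conte and Murre \cite{CM}, its middle cohomology is then supported on a divisor. A sign argument shows that the part of $T(X)^{\otimes2}$ which descends is $\Ex^2T(X)$.

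Schur--Weyl duality turns this one divisor into supports of high codimension for all Schur functors of $T(X)$. Finally, we compare these codimensions with the ones predicted by Hodge theory, using Zarhin's description of the Hodge group \cite{Zar} and the invariant theory of \cite[Sec.~2]{Var}.

\section{The generalized Hodge conjecture and generic cohomology}

All varieties are complex and all K3 surfaces are projective. Cohomology has rational coefficients unless stated otherwise.

\subsection{The generalized Hodge conjecture}
Let $V$ be a smooth projective variety. Denote by $N^cH^k(V)$ the space of classes which vanish outside a closed algebraic subset of codimension at least $c$. We write $N^c$ when $V$ and $k$ are clear, and we use the same symbol for the complexification. A sub-Hodge structure $M\subseteq H^k(V)$ has \emph{Hodge coniveau at least $c$} if $M^{p,q}=0$ for $p<c$. The space $N^cH^k(V)$ has this property.

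\begin{conj}[$\GHC(V,k,c)$]
Every sub-Hodge structure of $H^k(V)$ of Hodge coniveau at least $c$ is contained in $N^cH^k(V)$.
\end{conj}

The exterior product of a class in $N^c$ and a class in $N^{c'}$ lies in $N^{c+c'}$. We will also use the following fact.

\begin{lem}\cite{AK}\label{functorial}
A map $H^k(V)\to H^{k+2e}(V')$ induced by an algebraic correspondence sends $N^c$ into $N^{c+e}$.\qed
\end{lem}

\begin{lem}\label{reduction}
Suppose that algebraic correspondences induce an isomorphism
\[
\textstyle\bigoplus_iM_i(-e_i)\xrightarrow{\ \sim\ }H^k(V),
\]
where $e_i\geq0$ and $M_i\subseteq H^{k-2e_i}(V_i)$ are sub-Hodge structures. Assume that, for each $i$, all sub-Hodge structures of $M_i$ of Hodge coniveau at least $c-e_i$ lie in $N^{c-e_i}$. Then $\GHC(V,k,c)$ holds. Moreover, $c\leq k/4$ implies $c-e_i\leq(k-2e_i)/4$.
\end{lem}
\begin{proof}
Let $M\subseteq H^k(V)$ have Hodge coniveau at least $c$. Its projection to $M_i$ has Hodge coniveau at least $c-e_i$, and $M$ is contained in the sum of the images of these projections. Apply Lemma \ref{functorial}. The last assertion follows from $e_i\geq0$.
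\end{proof}

\subsection{Generic cohomology}
For a finitely generated field extension $F$ of $\C$, let $H^k(F)$ be the direct limit of $H^k(U)$ over the smooth varieties $U$ with function field $F$. If $V$ is a smooth projective model of $F$, the kernel of $H^k(V)\to H^k(F)$ is $N^1H^k(V)$. The image is the lowest piece $W_kH^k(F)$ of the weight filtration \cite[Cor.~3.2.17]{Del}.

A finite extension $F\subseteq F'$ is represented by finite \'etale covers. Hence $H^k(F)\to H^k(F')$ is injective and strict for the weight filtration. If the extension is Galois, the image is the space of Galois invariants.

\begin{lem}\label{uniruled vanishing}
If $F$ is the function field of a uniruled variety of dimension $d$, then $W_dH^d(F)=0$.
\end{lem}
\begin{proof}
After a finite extension, $F$ is the function field of $V\times\p^1$, with $V$ smooth projective of dimension $d-1$. If $V^\circ\subseteq V$ is a nonempty affine open subset, then $H^d(V^\circ\times\mathbb A^1)=H^d(V^\circ)=0$. So $H^d(V\times\p^1)\to H^d(F)$ is zero.
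\end{proof}

\section{The exterior square of the transcendental lattice}

The goal of this section is the following statement.

\begin{prop}\label{wedge two}
If $X$ is an elliptic K3 surface, then $\Ex^2T(X)\subseteq N^1H^4(X^2)$.
\end{prop}

The Jacobian fibration of $X$ is a K3 surface whose rational transcendental lattice is Hodge isometric to $T(X)$ \cite[Ch.~11, Sec.~4--5]{Huy16}. By Witt's theorem this isometry extends to $H^2$, and it is algebraic by \cite[Thm.~1.1]{Bus}. By Lemma \ref{functorial}, we may therefore assume that the fibration $\pi\colon X\to\p^1$ has a section. Then $X$ is birational to
\[
y^2=x^3+a(t)x+b(t),\qquad \deg a\leq8,\quad\deg b\leq12,
\]
with $\delta\coloneqq4a^3+27b^2\neq0$.

\subsection{The Inose fibration}
Let $K\coloneqq\C(t_1,t_2)$ and $K_0\coloneqq\C(t_1+t_2,t_1t_2)$. Write $a_i\coloneqq a(t_i)$, and define $b_i$ and $\delta_i$ in the same way. The elements
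\[
A\coloneqq-3a_1a_2,\qquad B\coloneqq\tfrac{27}{2}b_1b_2,\qquad D\coloneqq\tfrac1{16}\delta_1\delta_2
\]
are polynomials in $t_1+t_2$ and $t_1t_2$, of degrees at most $8$, $12$, and $24$. The \emph{Inose surface} is the surface over $K_0$ with coordinates $\xi,\eta,v$ and equation
\begin{equation}\label{inose}
\eta^2=\xi^3+A\xi+B+v+\frac Dv .
\end{equation}
As an elliptic surface over the $v$-line, it has Weierstrass coefficients $Av^4$ and $v^5(v^2+Bv+D)$. Since $D\neq0$, the second one, viewed as a form of degree $12$, has no zero of order six or more. Hence the minimal model of \eqref{inose} is a K3 surface.

Let $F_0$ be the function field of \eqref{inose} and let $F\coloneqq F_0\otimes_{K_0}K$. Thus $F$ is a quadratic extension of $F_0$, and both fields have transcendence degree four over $\C$.

The next lemma is classical over an algebraically closed field \cite{Ino,KK}. We need it over $K$ itself.

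\begin{lem}\label{dominant}
There is an embedding $F\subseteq\C(X^2)$ over $K$.
\end{lem}
\begin{proof}
We have $\C(X^2)=K(x_1,y_1,x_2,y_2)$ with $y_i^2=x_i^3+a_ix_i+b_i$. Put $s\coloneqq y_2/y_1$. Then $(x_1,x_2)$ is a generic point of the plane cubic
\begin{equation}\label{cubic}
s^2(x_1^3+a_1x_1+b_1)-(x_2^3+a_2x_2+b_2)=0
\end{equation}
over $K(s)$.

The invariants of degrees four and six of a ternary cubic form, suitably normalized, are the coefficients of a Weierstrass equation. This equation is smooth if and only if the cubic is, and in that case it defines the Jacobian over the ground field \cite{An}. A linear substitution $g$ multiplies the two coefficients by $(\det g)^4$ and $(\det g)^6$. For the cubic $x^3+y^3+\alpha x+\beta y+\gamma$ the equation is, up to a constant rescaling of the variables,
\begin{equation}\label{jacobian}
\eta^2=\xi^3-3\alpha\beta\,\xi-\alpha^3-\beta^3-\tfrac{27}4\gamma^2.
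\end{equation}
This can be checked as follows. The function $z=x+y$ exhibits the cubic as a double cover of the line, branched along
\[
-3z^4-6(\alpha+\beta)z^2-12\gamma z+(\alpha-\beta)^2.
\]
This quartic has invariants $I=144\alpha\beta$ and $J=432(4\alpha^3+4\beta^3+27\gamma^2)$, and $\eta^2=\xi^3-27I\xi-27J$ is a rescaling of \eqref{jacobian}.

The substitution $x=s^{2/3}x_1$, $y=-x_2$ has determinant $-s^{2/3}$. It brings \eqref{cubic} to the form above, with
\[
\alpha=s^{4/3}a_1,\qquad\beta=a_2,\qquad\gamma=s^2b_1-b_2.
\]
The two coefficients attached to \eqref{cubic} are therefore
\[
-3a_1a_2s^4\qquad\text{and}\qquad-\tfrac14s^4\big(\delta_1s^4-54b_1b_2s^2+\delta_2\big).
\]
Dividing them by $s^4$ and $s^6$, we get \eqref{inose} with $v=-\delta_1s^2/4$. In particular, \eqref{cubic} is smooth.

A smooth plane cubic has a finite morphism to its Jacobian, namely $P\mapsto\mathcal O(3P)\otimes\mathcal O(-1)$. This gives inclusions
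\[
F=K(v,\xi,\eta)\subseteq K(s,\xi,\eta)\subseteq K(s,x_1,x_2)\subseteq\C(X^2).\qedhere
\]
\end{proof}

\begin{lem}\label{uniruled}
The field $F_0$ is the function field of a uniruled fourfold.
\end{lem}
\begin{proof}
Put $(z_0:z_1:z_2)=(1:t_1+t_2:t_1t_2)$ and homogenize $A,B,D$ to forms of degrees $8,12,24$ in the $z_i$. Give $z_0,z_1,z_2,\xi,\eta,v$ the weights $1,1,1,4,6,12$. Then \eqref{inose} becomes the hypersurface of degree $24$
\[
Z\coloneqq\big\{v^2+(\xi^3+A\xi+B-\eta^2)v+D=0\big\}\subseteq\p(1,1,1,4,6,12).
\]
Its discriminant with respect to $v$ is not a square, because $D$ is nonzero and does not involve $\eta$. So $Z$ is integral, with function field $F_0$.

The ambient space is smooth outside $\{z_0=z_1=z_2=0\}$, and this locus meets $Z$ in a curve $Z_0$. The weights add up to $25$, so the dualizing sheaf of $Z\setminus Z_0$ is $\mathcal O(-1)$. Let $Z^\nu$ be the normalization of $Z$, and let $\Gamma\subseteq Z^\nu$ be a general complete intersection of three very ample divisors. This curve avoids the singular locus of $Z^\nu$ and the preimage of $Z_0$. Since the conductor is effective,
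\[
K_{Z^\nu}\cdot\Gamma\leq-\deg\mathcal O(1)|_\Gamma<0 .
\]
Choose a resolution of $Z^\nu$ which is an isomorphism over the smooth locus. Through its general point passes a curve of negative canonical degree. It is thus uniruled by the theorem of Miyaoka and Mori \cite{MM}.
\end{proof}

\subsection{Comparing the two involutions}
Let $U\subseteq\p^1\times\p^1$ be a nonempty affine open subset, stable under the exchange of the factors and disjoint from the diagonal. For $U$ small enough, we have three smooth projective families of surfaces over $U$:
\begin{itemize}
\item[(i)] The family $\mathscr A\coloneqq(\pi\times\pi)^{-1}(U)\subseteq X^2$ of abelian surfaces. It carries the involution $\tau$ which exchanges the factors of $X^2$.
\item[(ii)] The family $\mathscr I$ of K3 surfaces defined by \eqref{inose}, with function field $F$. It is pulled back from $U/\mathfrak S_2$, so it carries an involution $\theta$ whose field of invariants is $F_0$.
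\item[(iii)] A family $\mathscr W$ which resolves the rational map $\mathscr A\dashrightarrow\mathscr I$ of Lemma \ref{dominant}. It has morphisms $p\colon\mathscr W\to\mathscr A$ and $q\colon\mathscr W\to\mathscr I$ over $U$. On each fibre, $p$ is birational and $q$ is generically finite.
\end{itemize}
Both $\tau$ and $\theta$ lie over the exchange involution of $U$.

Let $g\colon\mathscr V\to U$ be one of these families. Then
\[
R^2g_*\Q=\mathbb T_{\mathscr V}\oplus\mathbb N_{\mathscr V},
\]
where the summands are the variations of Hodge structure whose very general fibres are the transcendental lattice and the N\'eron--Severi space. The fibres of all three families have geometric genus one. The transcendental lattice is the smallest sub-Hodge structure whose complexification contains $H^{2,0}$. Hence $p^*$ and $q^*$ induce isomorphisms
\[
\mathbb T_{\mathscr A}\simeq\mathbb T_{\mathscr W}\simeq\mathbb T_{\mathscr I}.
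\]
We identify these three variations and call them $\mathbb T$. The maps $\tau^*$ and $\theta^*$ are then two lifts to $\mathbb T$ of the involution of $U$.

\begin{lem}\label{sign}
There is a sign $\varepsilon\in\{1,-1\}$ such that $\theta^*=\varepsilon\tau^*$ on $\mathbb T$.
\end{lem}
\begin{proof}
The composition $e\coloneqq\theta^*\circ\tau^*$ is an automorphism of the variation $\mathbb T$ over the identity of $U$. It acts on the line bundle $\mathbb T^{2,0}$ by a function whose values are eigenvalues of $e$. Since $e$ is flat, this function is a constant $\varepsilon$. As $\theta^*$ and $\tau^*$ are involutions, $\varepsilon^2=1$. The kernel of $e-\varepsilon$ is now a rational sub-variation containing the $(2,0)$-part, so it is all of $\mathbb T$.
\end{proof}

Since $U$ is an affine surface, $H^i(U,R^jg_*\Q)=0$ for $i>2$. The Leray spectral sequence therefore gives a map $H^2(U,R^2g_*\Q)\to H^4(\mathscr V)$ whose image is the second step $L^2$ of the Leray filtration. Passing to the generic point, we get a map
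\[
\lambda_{\mathscr V}\colon H^2(U,R^2g_*\Q)\longrightarrow H^4(\C(\mathscr V)).
\]
These maps commute with $p^*$, $q^*$, $\tau^*$, and $\theta^*$.

\begin{lem}\label{NS part}
The map $\lambda_{\mathscr V}$ vanishes on $H^2(U,\mathbb N_{\mathscr V})$.
\end{lem}
\begin{proof}
We may shrink $U$ and pass to a finite \'etale cover. So assume that $\mathbb N_{\mathscr V}$ is constant and spanned by classes of divisors on $\mathscr V$. The image of $H^2(U,\mathbb N_{\mathscr V})$ in $H^4(\mathscr V)$ then consists of sums of products of these divisor classes with classes from $H^2(U)$. They vanish on the complement of the divisors.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wedge two}]
Let $\alpha\in T(X)\otimes T(X)$ satisfy $\tau^*\alpha=\varepsilon\alpha$, with $\varepsilon$ as in Lemma \ref{sign}. We first show that its image $\bar\alpha\in W_4H^4(\C(X^2))$ is zero.

Classes in $T(X)$ restrict to zero on the fibres of $\pi$. Their pullbacks to $\mathscr A$ by either projection thus lie in $L^1$. By multiplicativity of the Leray filtration, $\alpha|_{\mathscr A}\in L^2$. By Lemma \ref{NS part}, there exists $\beta\in H^2(U,\mathbb T)$ with $\lambda_{\mathscr A}(\beta)=\bar\alpha$. Replacing $\beta$ by $(\beta+\varepsilon\tau^*\beta)/2$, we may assume that $\tau^*\beta=\varepsilon\beta$. Then $\theta^*\beta=\beta$ by Lemma \ref{sign}.

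It follows that $\lambda_{\mathscr I}(\beta)\in H^4(F)$ is $\theta$-invariant, so it belongs to $H^4(F_0)$. Since
\[
q^*\lambda_{\mathscr I}(\beta)=\lambda_{\mathscr W}(\beta)=p^*\lambda_{\mathscr A}(\beta),
\]
its image in $H^4(\C(X^2))$ is $\bar\alpha$. By strictness it lies in $W_4H^4(F_0)$. This space is zero by Lemmas \ref{uniruled vanishing} and \ref{uniruled}. Hence $\bar\alpha=0$.

We have shown that the $\varepsilon$-eigenspace of $\tau^*$ in $T(X)^{\otimes2}$ is contained in $N^1$. The eigenspace for the eigenvalue $1$ is $\Sym^2T(X)$. It has a nonzero $(4,0)$-part, so it is not contained in $N^1$. Therefore $\varepsilon=-1$, and the eigenspace in question is $\Ex^2T(X)$.
\end{proof}

\section{The coniveau filtration on the tensor algebra}

In this section, $X$ is an elliptic K3 surface and $T\coloneqq T(X)$. We regard $T^{\otimes m}$ as a subspace of $H^{2m}(X^m)$. For the representation theory we refer to \cite{FH,GW}.

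\subsection{Schur functors}
For a partition $\mu$ we write $|\mu|$ for its size, $\mu_1$ for its largest part, $\mu'$ for its transpose, and $S_\mu$ for the Schur functor. By Schur--Weyl duality,
\[
T^{\otimes m}=\textstyle\bigoplus_{|\mu|=m}T_\mu ,
\]
where $T_\mu$ is the $S_\mu T$-isotypic component for $\mathrm{GL}(T)$. Each nonzero $T_\mu$ is irreducible under $\mathrm{GL}(T)\times\mathfrak S_m$.

\begin{prop}\label{schur}
For every partition $\mu$ of $m$, we have $T_\mu\subseteq N^j$ with
\[
j\coloneqq\min\{m-\mu_1,\lfloor m/2\rfloor\}.
\]
\end{prop}
\begin{proof}
By Proposition \ref{wedge two}, the $\mathrm{GL}(T)$-subrepresentation
\[
P\coloneqq(\Ex^2T)^{\otimes j}\otimes T^{\otimes(m-2j)}
\]
lies in $N^j$. So does the sum $P'$ of its translates under $\mathfrak S_m$. Since $P'$ is stable under $\mathrm{GL}(T)\times\mathfrak S_m$, it contains $T_\mu$ as soon as $S_\mu T$ occurs in $P$.

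We may assume $S_\mu T\neq0$. By Pieri's rule, its multiplicity in $P$ is the Kostka number of shape $\mu'$ and content $(2^j,1^{m-2j})$. This number is positive if and only if $\mu'$ dominates $(2^j,1^{m-2j})$. After transposing, the condition says that $(m-j,j)$ dominates $\mu$. This amounts to $\mu_1\leq m-j$, which holds.
\end{proof}

\begin{cor}\label{det}
Let $r\coloneqq\dim T$. Then $\det T\in N^{\lfloor r/2\rfloor}$ and $\det T\otimes T^{\otimes(r-2)}\subseteq N^{r-1}$.
\end{cor}
\begin{proof}
The first claim is the case $\mu=(1^r)$ of Proposition \ref{schur}. For the second, every $S_\mu T$ occurring in $\Ex^rT\otimes T^{\otimes(r-2)}$ has $|\mu|=2r-2$ and $\mu_1\leq r-1$.
\end{proof}

\begin{rmk}\label{cancel}
A Hodge class in $N^{r-1}H^{2r}$ is algebraic. Indeed, by semisimplicity it is the Gysin image of a Hodge class of degree two on a resolution of its support. Hence $\det T$ would be algebraic if $\alpha\otimes T\subseteq N^c$ always implied $\alpha\in N^c$. The generalized Hodge conjecture predicts this implication when $\alpha$ runs through $\det T\otimes T^{\otimes i}$, but we cannot prove it.
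\end{rmk}

\subsection{Representations of the Lefschetz group}
The field $E$ is totally real or CM. Write $T_\C=\bigoplus_\s V_\s$ for its eigenspace decomposition, indexed by the embeddings $\s\colon E\hookrightarrow\C$. The intersection form identifies $V_{\bar\s}$ with the dual of $V_\s$. Let $L$ be the group of $E$-linear isometries of $T_\C$. Then
\[
L=\textstyle\prod_\s\mathrm O(V_\s)\qquad\text{or}\qquad L=\prod_{\{\s,\bar\s\}}\mathrm{GL}(V_\s),
\]
according as $E$ is totally real or CM. We need three known facts.
\begin{itemize}
\item[(a)] The identity component $L^\circ$ is the group of complex points of the Hodge group of $T$ \cite[Thm.~2.2.1, Thm.~2.3.1]{Zar}.
\item[(b)] If $E$ is totally real, then $\dim V_\s\geq3$ \cite[Lem.~3.2]{vG}.
\item[(c)] Up to permutation of the factors, the $L$-invariant tensors are spanned by products of invariants of degree two, and the latter form the space $E\otimes_\Q\C$ \cite[Sec.~2.3]{Var}. Hence, if the Hodge conjecture holds for $X^2$, every $L$-equivariant map $T_\C^{\otimes d}\to T_\C^{\otimes m}$ is a complex linear combination of algebraic correspondences.
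\end{itemize}

Let $W\subseteq T_\C^{\otimes m}$ be an irreducible subrepresentation of $L$. It is described by a partition $\mu^\s$ for each $\s$, as follows. If $E$ is totally real, then $W$ is isomorphic to the tensor product of the traceless parts of the $S_{\mu^\s}V_\s$, and the first two columns of $\mu^\s$ contain at most $\dim V_\s$ boxes \cite[Sec.~19.5]{FH}. If $E$ is CM, then $W$ is isomorphic to the tensor product, over the pairs $\{\s,\bar\s\}$, of the traceless parts of $S_{\mu^\s}V_\s\otimes S_{\mu^{\bar\s}}V_{\bar\s}$.

Let $\mu(W)$ be the partition whose parts are all the parts of all the $\mu^\s$. Each contraction removes two tensor factors, so $m-|\mu(W)|$ is even and non-negative.

The next two lemmas express the coniveau of $W$, and the prediction of Hodge theory, in terms of this partition.

\begin{lem}\label{lower bound}
Assume the Hodge conjecture for $X^2$, and put $\mu\coloneqq\mu(W)$. Then $W\subseteq N^j$ with $j\coloneqq\min\{m-\mu_1,\lfloor m/2\rfloor\}$. If $\mu$ has at most two parts, then $W\subseteq N^{m-\mu_1}$.
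\end{lem}
\begin{proof}
Put $d\coloneqq|\mu|$. The representation $\bigotimes_\s S_{\mu^\s}V_\s$ occurs in $S_\mu T_\C$. Indeed, its multiplicity is the coefficient of the Schur function $s_\mu$ in $\prod_\s s_{\mu^\s}$. Transposing all partitions does not change this coefficient, and it equals one because $\mu'=\sum_\s(\mu^\s)'$.

Hence $(T_\mu)_\C\subseteq T_\C^{\otimes d}$ contains an $L$-subrepresentation $W_0$ isomorphic to $W$. By Proposition \ref{schur}, we have $W_0\subseteq N^i$ with $i\coloneqq\min\{d-\mu_1,\lfloor d/2\rfloor\}$. Since $L$ is reductive, some equivariant map $T_\C^{\otimes d}\to T_\C^{\otimes m}$ sends $W_0$ onto $W$. By (c) and Lemma \ref{functorial}, we get $W\subseteq N^{i+m-d}$. It remains to note that
\[
i+m-d=\min\{m-\mu_1,\ m-\lceil d/2\rceil\}.
\]
This is at least $j$. If $\mu$ has at most two parts, then $\mu_1\geq\lceil d/2\rceil$ and it equals $m-\mu_1$.
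\end{proof}

\begin{lem}\label{upper bound}
Let $M\subseteq T^{\otimes m}$ be a sub-Hodge structure of Hodge coniveau at least $c$. Let $W$ be an irreducible subrepresentation of the $L$-span of $M_\C$, and put $\mu\coloneqq\mu(W)$. Then $\mu_1\leq\max\{1,m-c\}$. If $\mu$ has at most two parts, then $\mu_1\leq m-c$.
\end{lem}
\begin{proof}
Say that a cocharacter of $L$ has \emph{type $\s$} if it has weight $1$ on a line in $V_\s$, weight $-1$ on a line in $V_{\bar\s}$, and weight $0$ on the orthogonal complement of these two lines. Any two cocharacters of type $\s$ are conjugate under $L^\circ$; in the totally real case this uses (b).

The Hodge decomposition of $T$ defines a cocharacter $h$ of type $\s_0$, where $T^{2,0}\subseteq V_{\s_0}$. It acts with weight $p-m$ on classes of type $(p,2m-p)$. So its weights on $M_\C$ are at most $m-c$. Since $M$ is rational, the same holds for the conjugates of $h$ under $\mathrm{Aut}(\C)$, and all types $\s$ occur among these. By (a), the space $M_\C$ is stable under $L^\circ$. The bound therefore holds on $M_\C$ for every cocharacter of every type. This set of cocharacters is stable under conjugation by $L$, so the bound also holds on the $L$-span of $M_\C$, and in particular on $W$.

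We now compute the largest weight on $W$ of a cocharacter of type $\s$. If $E$ is CM, it is at least $\mu^\s_1$ whenever $\mu^\s$ is nonempty, because $\mu_1^\s$ is then the first entry of the highest weight for $\mathrm{GL}(V_\s)$.

Let $E$ be totally real. Put $l\coloneqq\dim V_\s$ and let $u$ be the length of the first column of $\mu^\s$. If $u\leq l/2$, then $\mu^\s$ is a highest weight of $W$ for $\mathrm{SO}(V_\s)$. If $u>l/2$, the same holds after replacing the first column by one of length $l-u$ \cite[Thm.~19.22]{FH}. This replacement preserves the first row unless $\mu^\s=(1^l)$.

In both cases we conclude that a nonempty $\mu^\s$ satisfies $\mu^\s_1\leq m-c$, unless $E$ is totally real and $\mu^\s=(1^l)$. In the exceptional case $\mu_1^\s=1$, and $\mu$ has at least three parts by (b). As $M\neq0$ forces $c\leq m$, the bound is trivial for empty partitions.
\end{proof}

\section{Powers of elliptic K3 surfaces and hyper-K\"ahler varieties}

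\begin{thm}\label{main}
Let $X$ be an elliptic K3 surface such that the Hodge conjecture holds for $X^2$. Then $\GHC(X^n,k,c)$ holds for all $n$, all $k$, and all $c\leq k/4$, and $\GHC(X^2,k,c)$ holds for all $k$ and $c$. The hypothesis is satisfied if $E$ is $\Q$ or a CM field.
\end{thm}
\begin{proof}
The cohomology of $X$ is the direct sum of $T$ and a space of algebraic classes. By the K\"unneth formula, $H^k(X^n)$ is a direct sum of Hodge structures $T^{\otimes m}(-e)$ with $e\geq0$, embedded by algebraic correspondences. By Lemma \ref{reduction}, it suffices to show that a sub-Hodge structure $M\subseteq T^{\otimes m}$ of Hodge coniveau at least $c$ lies in $N^c$ when $1\leq c\leq m/2$.

Decompose the $L$-span of $M_\C$ into irreducible representations $W$. Since $m-c\geq1$, Lemma \ref{upper bound} gives $\mu(W)_1\leq m-c$. Since $c\leq\lfloor m/2\rfloor$, Lemma \ref{lower bound} then gives $W\subseteq N^c$. Hence $M\subseteq N^c$.

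For $X^2$ only $m\leq2$ occurs. The Hodge structure $T$ has no nonzero sub-Hodge structure of positive Hodge coniveau. For $T^{\otimes2}$, we have just treated $c=1$, and $c=2$ is the hypothesis.

The last assertion is clear for $E=\Q$. For CM fields it is proved in \cite{Bus} and \cite[Cor.~0.4]{Huy19}.
\end{proof}

\begin{rmk}
The theorem says that the whole generalized Hodge conjecture becomes true after adding factors. If $M\subseteq H^k(X^n)$ has Hodge coniveau at least $c$, with $c$ arbitrary, then $M\otimes H^2(X)^{\otimes m}\subseteq N^c$ as soon as $k+2m\geq4c$.
\end{rmk}

\begin{cor}\label{hilb}
Let $X$ be as in Theorem \ref{main}. Then $\GHC(X^{[n]},k,c)$ holds for $c\leq k/4$. It holds for all $k$ and $c$ if $n=2$, or if $n\leq5$ and $E=\Q$.
\end{cor}
\begin{proof}
By \cite{dCM}, algebraic correspondences induce an isomorphism
\[
\textstyle\bigoplus_\nu H^{k-2(n-l)}(X^l)^{\mathfrak S_\nu}(l-n)\xrightarrow{\ \sim\ }H^k(X^{[n]}).
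\]
Here $\nu$ runs over the partitions of $n$, the integer $l$ is the number of parts of $\nu$, and $\mathfrak S_\nu$ permutes equal parts. The first claim and the case $n=2$ follow from Lemma \ref{reduction} and Theorem \ref{main}.

Let $n\leq5$ and $E=\Q$. A partition of $n$ has at most two distinct parts, so $\mathfrak S_\nu$ is a product of at most two symmetric groups. By Lemma \ref{reduction}, it suffices to consider a sub-Hodge structure
\[
M\subseteq\Sym^iT\otimes\Sym^jT\subseteq T^{\otimes(i+j)}
\]
of Hodge coniveau at least $c$. The space $\Sym^iT_\C\otimes\Sym^jT_\C$ is stable under $L=\mathrm O(T_\C)$. By taking traces, we see that each of its irreducible constituents $W$ occurs in the traceless part of some $\Sym^{i'}T_\C\otimes\Sym^{j'}T_\C$. By Pieri's rule, $\mu(W)$ has at most two parts. The second assertions of Lemmas \ref{upper bound} and \ref{lower bound} now give $M\subseteq N^c$.
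\end{proof}

\begin{thm}\label{HK}
Let $Y$ be a projective hyper-K\"ahler variety of $\mathrm{K3}^{[n]}$-type, with $n\geq2$ and Picard number at least six. Assume that the endomorphism field $E$ of $T(Y)$ is $\Q$ or a CM field. Then $\GHC(Y,k,c)$ holds for $c\leq k/4$. It holds for all $k$ and $c$ if $n=2$, or if $n\leq5$ and $E=\Q$.
\end{thm}
\begin{proof}
By the Hasse--Minkowski theorem, $\mathrm{NS}(Y)_\Q$ is the orthogonal sum of a hyperbolic plane and a negative definite space of dimension at least four, and the latter contains a vector $w$ of square $2-2n$. By Witt cancellation, $w^\perp\subseteq H^2(Y)$ is isometric to the rational K3 lattice. The surjectivity of the period map gives a K3 surface $X$ and a Hodge isometry $H^2(X)\simeq w^\perp$. Since $\mathrm{NS}(X)_\Q$ contains a hyperbolic plane, $X$ is projective and elliptic. Its endomorphism field is $E$, and there is a rational Hodge isometry $H^2(X^{[n]})\simeq H^2(Y)$.

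Markman \cite{Mar} proved that such an isometry lifts to an isomorphism $H^*(X^{[n]})\to H^*(Y)$ which is induced by an algebraic correspondence and which either preserves or reverses the grading. In the second case, we precompose it with the algebraic isomorphisms $H^k(X^{[n]})\simeq H^{4n-k}(X^{[n]})$ provided by the Lefschetz standard conjecture, which holds for $X^{[n]}$ by \cite{ChM}. We obtain algebraic isomorphisms $H^k(X^{[n]})\simeq H^k(Y)$ for all $k$. The theorem follows from Lemma \ref{reduction} and Corollary \ref{hilb}.
\end{proof}

\end{document}
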